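\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\oX}{\overline{X}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
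\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title[Dolbeault cohomological dimension]{The Dolbeault cohomological dimension of locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32F10, 32N15, 11F50, 14G35}
\keywords{Dolbeault cohomology, Jacobi forms, toroidal compactifications, $q$-ample divisors}

\begin{abstract}
Let $X$ be an irreducible neat arithmetic quotient of a bounded symmetric domain, of dimension $N$ and $\Q$-rank $r$. We prove that the Dolbeault cohomology of every holomorphic vector bundle on $X$, with no growth condition, vanishes above degree $N-r$, and that this bound is sharp. For this we resolve thickenings of the Baily--Borel boundary by sheaves of Jacobi forms. We deduce that a boundary divisor of a perfect cone compactification is $(N-r)$-ample, and that the associated Laplacians have spectral gaps which decay at most exponentially.
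\end{abstract}

\maketitle

\section{Introduction}
The function theory of non-compact arithmetic quotients $X=\Gamma\backslash\mD$ of bounded symmetric domains has been studied through their behaviour at infinity ever since Andreotti and Grauert \cite{AG61} and Borel \cite{Bo} proved their pseudoconcavity theorems. The distance of a complex manifold from being Stein is measured by its \emph{Dolbeault cohomological dimension}. This is the largest $i$ such that $H^i(X,E)\neq0$ for some holomorphic vector bundle $E$. The topological counterpart is known. If $X$ has complex dimension $N$ and $\Q$-rank $r$, then $\Gamma$ has cohomological dimension $2N-r$, by Borel and Serre \cite{BS}.

Less is known about coherent cohomology. For $r\geq1$ a general theorem of Malgrange \cite{Ma} gives vanishing in degree $N$, and in a few small cases, such as Siegel threefolds, one can use an explicit affine covering. The problem of finding the cohomological dimension of the Siegel modular variety is raised in \cite{Gr}. For the moduli space of curves the Dolbeault dimension was bounded by Mondello \cite{Mo}. The results closest to ours are those of Aoki \cite{Ao} and of Bruinier and Raum \cite{BR15,BR24} on the modularity of formal Fourier--Jacobi series. Under duality they concern algebraic cohomology in degree $N-1$.

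In this paper we determine the Dolbeault cohomological dimension in general. We show (Theorem \ref{main}) that for irreducible $X$ and every holomorphic vector bundle $E$ one has
$$H^i(X,E)=0\qquad\text{for all } i>N-r,$$
and that $N-r$ cannot be lowered. The dimension is thus $n^2-n$ for Hermitian modular varieties of degree $n$, and $17$ for moduli spaces of quasi-polarized K3 surfaces. For Hilbert--Siegel varieties of genus $g$ over a field of degree $d$ it is $dg(g+1)/2-g$. Dually, the $\db$-equation on $X$ is solvable with compact support in all degrees below $r$.

We argue by induction on $r$, and there are two difficulties. The first is to pass from the boundary components to $X$. Jacobi forms are sections of projectively flat bundles on the boundary components, so the induction applies to them once they vanish to high order at the deeper cusps. We construct a resolution all of whose terms have this property. In rank two this is Aoki's estimate. In general it shows that the algebraic cohomology above degree $N-r$ is finite dimensional. We then show that a non-zero class would come from a local system, which \cite{BS} excludes. The idea of turning finiteness into topology goes back to Ogus \cite{Og} and Hartshorne--Speiser \cite{HS}, who treat open subsets of projective space. For us Hecke correspondences take the place of homogeneity.

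The second difficulty is that algebraic and analytic cohomology of an open variety differ in general (cf. \cite{Ha}, Chapter VI). A form of arbitrary growth is an infinite sum of forms with poles of order $m$ along the boundary. To sum the solutions of the corresponding $\db$-equations we need bounds which are exponential in $m$, and we know no metric whose curvature supplies them. Instead we apply our resolution to sequences of sheaves. This shows that doubling $m$ costs at most a factor $e^{Cm}$.

The paper is arranged as follows. Section \ref{s2} contains the reduction theory and the statement to be proved by induction (Theorem \ref{pos}). In section \ref{s3} we draw its consequences for projectively flat bundles. The resolution is constructed in section \ref{s4}. Section \ref{s5} contains the argument with Hecke correspondences. In section \ref{s6} we prove the spectral gap and the main theorem.

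Our method is cohomological. It does not produce an exhaustion function with $r$ positive Levi eigenvalues, as in \cite{AG62}, and we make no claim about the existence of one.

\section{The boundary and the perfect cone compactification}\label{s2}
Let $G$ be a connected adjoint group over $\Q$ of $\Q$-rank $r$, with no $\Q$-factor that is compact over $\R$. Assume that its symmetric space $\mD$ is Hermitian, of dimension $N$. Let $\Gamma\subset G(\Q)^+$ be a neat arithmetic group, put $X=\Gamma\backslash\mD$, and let $X^*$ be the Baily--Borel compactification. The canonical bundle $\omega$ of $X$ extends to an ample line bundle on $X^*$ \cite{Mu}. Sheaves are analytic, except in section \ref{s5}. On projective varieties we use GAGA without comment. The letter $C$ denotes constants which may change from line to line.

\subsection{Boundary components}
We recall some facts from \cite{AMRT}, Chapters II and III. The letter $F$ denotes a rational boundary component. We allow $F=\mD$, which we write as $0$. Let $W_F$ be the unipotent radical of the normalizer of $F$. Its centre $U_F$ is a real vector space containing the lattice $\Gamma\cap U_F$ and a self-adjoint homogeneous open cone $\mC_F$. Let $\mC_F^\vee$ be the open dual cone. The normalizer of $F$ in $\Gamma$ acts on $U_F$ through an arithmetic group $\Gamma_F$, which acts freely on $\mC_F^\vee$.

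Write $F\leq F'$ if $F'$ lies in the closure of $F$. The closures of the $\mC_F$ with $F\leq F'$ are the rational faces of $\overline{\mC}_{F'}$. Let $\rk F$ be the length of a maximal chain from $0$ to $F$. Every rational vector of $\overline{\mC}_F$ is a sum of rational vectors in cones of rank one. The join of $j$ faces of rank one has rank at most $j$. Indeed, in each $\Q$-simple factor these faces have the same Jordan rank, and the Jordan rank is subadditive.

The component $F$ is the symmetric domain of a group of $\Q$-rank $r-\rk F$. Its boundary components are the $F'\geq F$. The corresponding cone $\mC_{F'/F}$ is the image of $\mC_{F'}$ under a linear projection. Let $Y_F$ be the quotient of $F$ by the elements of $\Gamma$ that normalize $F$ and centralize $U_F$. It is a variety of the same kind as $X$, and there is a finite map $\iota_F:Y_F^*\to X^*$.

On $\mD_F=U_{F,\CC}\cdot\mD$ there are maps $p_F:\mD_F\to F$ and $\Phi_F:\mD_F\to U_F$, with $\mD=\Phi_F^{-1}(\mC_F)$. The group $W_F$ is transitive on the fibres of $(p_F,\Phi_F)$. For $F\leq F'$, the map $p_F$ carries $(p_{F'},\Phi_{F'})$ to the analogous maps for the domain $F$. The stabilizer $\Gamma_x$ of $x\in F$ acts trivially on $F$, and its image in $\Gamma_F$ has finite index. Let $\mC_F^0$ be the convex hull of the lattice points in $\mC_F$. For $\Omega$ a neighbourhood of $x$ in $F$ and $t$ large, the sets
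\begin{equation}\label{nbd}
\Gamma_x\backslash\{p_F\in\Omega,\ \Phi_F\in t\,\mC_F^0\}
\end{equation}
are the traces on $X$ of a fundamental system of neighbourhoods of $x$ in $X^*$.

For $F\leq F'$ and $T'\in\mC_{F'}^\vee$, write $T'|F$ for the restriction to $U_F$. Define the Schur complement by
$$(T'/F)(w)=\inf\{T'(y)\mid y\in\mC_{F'} \text{ projects to } w\}.$$
Completing the square shows that $T'/F$ lies in $\mC_{F'/F}^\vee$ and that its formation commutes with restriction. It also shows that $\det T'$ is a constant times $\det(T'|F)\det(T'/F)$, and that $W_F$ is transitive on the $T'$ with given $T'|F$ and $T'/F$.

\subsection{Successive minima}
Take any $\Gamma$-admissible fan. Write a generator of one ray in each $\Gamma$-orbit as a sum of rational vectors in cones of rank one. Let $\Lambda$ be the union of the $\Gamma$-orbits of these finitely many vectors, and put $\Lambda_F=\Lambda\cap\overline{\mC}_F$. Every point of $\mC_F$ is then a non-negative combination of elements of $\Lambda_F$.

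For $T\in\mC_F^\vee$ put $\mu(T)=\min_{v\in\Lambda_F}T(v)$. Let $\Ht(T)$ be the least $b$ such that the $v\in\Lambda_F$ with $T(v)\leq b$ lie in no common proper face. For $F=0$ put $\mu=\infty$ and $\Ht=0$. We make the same choices for the domains $F$, equivariantly under $\Gamma$, so that $\mu(T'/F)$ and $\Ht(T'/F)$ are defined.

\begin{lemma}\label{red} Fix $0<a<b$.
\begin{enumerate}
\item One has $T(y)\gg\Ht(T)$ for $y\in\mC_F^0$, and $\det T\gg\mu(T)^{\deg\det}$. For $y$ fixed and $T$ in a Siegel set, $T(y)\ll\Ht(T)$. The set where $\mu\geq a$ and $\Ht\leq b$ is relatively compact in $\mC_F^\vee$ modulo $\Gamma_F$.
\item Let $F\leq F'$, and suppose that $\mu(T'|F)\geq a$ and $\Ht(T'|F)\leq b$. A positive lower bound for either of $\mu(T')$, $\mu(T'/F)$ implies one for the other. Under such a bound $\Ht(T')\ll1+\Ht(T'/F)$. Moreover, for $x\in F'$, some element of $\Gamma_x$ then moves $F$ into a fixed finite set, $T'|F$ into a fixed compact set, and $T'$ into a fixed finite union of Siegel sets.
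\end{enumerate}
\end{lemma}

\begin{proof}
A maximal flag $0=F_0<\dots<F_\rho=F$ gives rational forms $e_1,\dots,e_\rho$ which are non-negative on $\mC_F$. The face $\overline{\mC}_{F_{j-1}}$ is cut out by $e_j=\dots=e_\rho=0$. A Siegel set consists of the $T=g\cdot\sum t_je_j$, with $g$ in a compact subset of the stabilizer of the flag and $t_j\ll t_{j+1}$. On it $T\asymp\sum t_je_j$ as functions on $\mC_F$. Finitely many Siegel sets cover $\mC_F^\vee$ modulo any arithmetic group (\cite{AMRT}, II.4).

A lattice vector $y\in\overline{\mC}_F$ outside $\overline{\mC}_{F_{j-1}}$ therefore has $T(y)\gg t_j$. A fixed $y\in\overline{\mC}_{F_j}$ has $T(y)\ll t_j$. Since $\Lambda_F$ has bounded denominators, $\mu(T)\asymp t_1$ and $\Ht(T)\asymp t_\rho$. Also $\det T$ is comparable to a monomial in the $t_j$. This gives (1).

For (2), suppose first that $\mu(T'/F)\gg1$. Use $\Gamma_x$ to move $F$ into a finite set, $T'|F$ into a compact set and $T'/F$ into one of finitely many Siegel sets. Then use $\Gamma\cap W_F$ to make the remaining coordinate bounded. For the resulting flag through $F$, with $i=\rk F$, we have $t_1\asymp\dots\asymp t_i\asymp1\ll t_{i+1}$. So $T'$ lies in a fixed Siegel set, and all the assertions follow.

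Suppose conversely that $\mu(T')\gg1$. Choose $F''$ of rank $i+1$ between $F$ and $F'$ on which $\mu(T'/F)$ is attained. By (1), $\det(T'|F'')\gg1$. This determinant is comparable to a positive power of $\mu(T'/F)$.
\end{proof}

The proof also shows that another choice of $\Lambda$ changes $\mu$ by a bounded factor.

\subsection{The boundary divisor}
We use Voronoi's construction. Let $\Pi_F$ be the set of linear forms which are at least $1$ on $\Lambda_F$. These are non-negative on $\mC_F$. The bound for the determinant, applied to small perturbations, shows that $\Pi_F\subset\mC_F^\vee$. Hence $\Pi_F$ is a locally finite rational polyhedron. Its vertices have $\mu=\Ht=1$, so they fall into finitely many $\Gamma_F$-orbits. After rescaling $\Lambda$ they are integral. On $\mC_F$ and its rational faces put
$$\psi(y)=\min_{T\in\Pi_F}T(y)=\max\Big\{\sum a_v\ \Big|\ y=\sum_{v\in\Lambda_F}a_vv,\ a_v\geq0\Big\}.$$
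The second expression is compatible with passing to a face. So the normal fans of the $\Pi_F$ form an admissible fan with polarization function $\psi$.

By \cite{AMRT}, IV.2, we obtain a projective toroidal compactification $\oX$, with rational singularities. The function $\psi$ defines an effective Cartier divisor $B$ whose support is the whole boundary, and $-B$ is ample over $X^*$. Put $L=\mO(B)$.

Fix a smooth projective refinement $\tX\to\oX$. We keep the letters $B$, $L$, $\omega$ for the pullbacks. Let $\pi:\tX\to X^*$ be the projection. Let $B_1$ be an effective divisor with the same support as $B$ such that $-B_1$ is $\pi$-ample, and fix an ample bundle $A=\omega^{a_0}(-B_1)$. The canonical bundle of $\tX$ is $K=\omega(-B_{\rm red})$. We fix smooth metrics on $\tX$ and on these bundles.

\begin{thm}\label{pos}
\begin{enumerate}
\item The bundle $L$ is $(N-r)$-ample on $\oX$. That is, for every coherent $\mF$ one has $H^i(\oX,\mF\otimes L^m)=0$ for $i>N-r$ and $m$ large.
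\item Fix $k\geq0$. There is $C$ such that for $j<r$ and $m$ large, all eigenvalues of the $\db$-Laplacian on $(0,j)$-forms on $\tX$ with values in $K\otimes\omega^k\otimes L^{-m}$ are at least $e^{-Cm}$.
\end{enumerate}
\end{thm}

For $r=0$ there is nothing to prove. The induction step is completed in section \ref{s6}.

\section{Cohomology of projectively flat bundles}\label{s3}
\subsection{Tame sequences}
Let $E_m$ ($m\geq1$) be Hermitian holomorphic bundles on $\tX$. A sequence of sections is \emph{tame} if it is locally bounded by $e^{Cm}$. We write $(E_m)^\flat$ for the sheaf of tame holomorphic sequences, and we freely discard finitely many $m$.

Our bundles will have local trivializations, on open sets independent of $m$, which distort the metric by at most $e^{Cm}$. By the $L^2$ Dolbeault lemma, $(E_m)^\flat$ then has a fine resolution. Its global sections are the sequences of forms with $\|\beta_m\|+\|\db\beta_m\|\leq e^{Cm}$ in the $L^2$-norm.

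Let $\eps=(\eps_m)$ be any sequence in $(0,1]$. For a sheaf of sequences $\mS$ put $\mS/\eps=\mS/\eps\mS$. Multiplication by $\eps$ is injective, so this operation preserves short exact sequences.

Suppose that the Laplacian in degree $j$ is at least $\sigma^2>0$. The Hodge decomposition of a form of degree $j$ then gives
\begin{equation}\label{hodge}
\beta=\db\beta_1+\beta_2,\qquad \|\beta_1\|\leq\sigma^{-1}\|\beta\|,\quad\|\db\beta_1\|\leq\|\beta\|,\quad\|\beta_2\|\leq\sigma^{-1}\|\db\beta\|.
\end{equation}
If this holds for $E_m$ with $\sigma\geq e^{-Cm}$, it follows that $H^j((E_m)^\flat/\eps)=0$ for every $\eps$.

\begin{definition}
Let $\delta$ be a $\Q$-line bundle on $X^*$ with a smooth metric. A Hermitian holomorphic bundle $\mV$ on $X$ is \emph{$\delta$-flat} if its curvature is that of $\delta$ times the identity.
\end{definition}

Near $x\in F$, a trivialization of $\delta$ identifies $\mV$ with the flat bundle of a unitary representation of $\Gamma_x$. So its sections have Fourier expansions along $U_F$, whose exponents are real linear forms $S$. For real $n>0$, let $\mI_n(\mV)$ be the sheaf on $X^*$ of holomorphic sections of $\mV$ whose exponents satisfy $S(v)>n$ for all $v\in\Lambda_F$, at every boundary point. This does not depend on the trivialization, since functions on $X^*$ have non-negative exponents. Put $\mI_n=\mI_n(\mO_X)$.

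A sequence of sections of such sheaves is called tame if it is tame on $X$. No condition along the boundary is needed. Indeed, by Cauchy's formula on polydiscs, a holomorphic sequence on $\tX$ which is tame off $B$ is tame everywhere.

\begin{lemma}\label{push}
For $m\geq1$ one has $R\pi_*(K\otimes\omega^k\otimes L^{-m})=\mI_m\otimes\omega^{k+1}$. The same holds for the sheaves of tame sequences, and for their quotients by $\eps$.
\end{lemma}

\begin{proof}
The sections of the direct image are those whose exponents satisfy $T(u)>m\psi(u)$ on all rays of the fan. This is equivalent to $\mu(T)>m$.

The total space of $L$ maps properly and birationally to $\mathrm{Spec}_{X^*}\bigoplus_{m\geq0}\pi_*L^{-m}$. The higher direct images of its canonical bundle vanish by \cite{GR}. The preimage of the vertex section $X^*$ is the zero section $\tX$. Germs of canonical forms along $\tX$ are the tame sequences of sections of $K\otimes L^{-m}$. Proper base change now proves the claim for tame sequences. A single $m$ gives a direct summand, and the claim modulo $\eps$ follows from the long exact sequence.
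\end{proof}

\subsection{Bounded families}
A family of holomorphic bundles on $\tX$ is \emph{bounded} if its members are trivialized on one finite open cover, with transition matrices uniformly bounded in operator norm. The ranks may be arbitrary. A partition of unity gives them metrics of uniformly bounded curvature.

For a $\delta$-flat $\mV$, let $E$ be the sheaf on $\tX$ of its locally bounded sections. This is Deligne's extension. It has local frames $z^\alpha v$, with $v$ flat and orthonormal and with exponents $\alpha$ in $[0,1)$. For fixed $\delta$ these $E$ form a bounded family. Indeed, the transition matrices are uniformly bounded on compact sets disjoint from $B$. By the maximum principle they are uniformly bounded after shrinking the charts.

\begin{lemma}\label{bdd}
Let $E$ run over a bounded family.
\begin{enumerate}
\item There is $b>0$ such that every $E^\vee\otimes A^b$ is globally generated. There are exact sequences
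$$0\to E\to H\otimes A^b\to E'\to0,$$
with $H$ a Hermitian vector space and $E'$ in a bounded family. The maps, and local splittings of them, are uniformly bounded.
\item There is $n_0$ with $R^i\pi_*E(-nB_1)=0$ for $i>0$ and $n\geq n_0$. The same holds for $(E_m(-n_mB_1))^\flat$ if $n_0\leq n_m=O(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The constants in the H\"ormander--Nakano estimate (\cite{Dem}, VIII.6) depend on a lower bound for the curvature, and not on the rank. Apply the estimate with a logarithmic pole at a point $z$. For one large $b$, the evaluation map from $H^0(E^\vee\otimes A^b)$ to the fibre at $z$ then has a uniformly bounded right inverse. By Cauchy's estimates this inverse can be corrected to a bounded holomorphic right inverse on a ball of uniform radius. This splits the evaluation map on the ball and trivializes its kernel. Dualizing gives (1).

For (2), apply the same estimate on the preimage of a small Stein open subset of $X^*$. This preimage is weakly pseudoconvex, and $\mO(-B_1)$ is positive on it.
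\end{proof}

\begin{prop}\label{twist}
Assume Theorem \ref{pos} for $X$. Fix $\delta$ and an ample line bundle $\lambda$ on $X^*$. There is $C_0\geq1$ with the following properties for all $j<r$ and $k\geq0$.
\begin{enumerate}
\item If $\mV$ is $\delta$-flat and $n\geq C_0(k+1)$, the inclusion $\mI_{C_0n}(\mV)\otimes\lambda^k\to\mI_n(\mV)\otimes\lambda^k$ induces zero on $H^j(X^*,\cdot)$.
\item For $\delta$-flat $\mV_m$, any $a>0$ and any $\eps$, so does the map
$$(\mI_{C_0am}(\mV_m)\otimes\lambda^k)^\flat/\eps\to(\mI_{am}(\mV_m)\otimes\lambda^k)^\flat/\eps.$$
\end{enumerate}
\end{prop}

\begin{proof}
Totaro (\cite{To}, \S6) proved that in characteristic zero a $q$-ample line bundle $L$ on a projective variety is uniformly $q$-ample. That is, for $A_0$ ample there is $C$ with $H^i(L^n\otimes A_0^{-t})=0$ for $i>q$, $t\geq1$ and $n\geq Ct$. Take $A_0=\lambda^{l}\otimes L^{-1}$ on $\oX$, with $l$ large. Fix $k_0\geq0$, and resolve the bundles $\omega^{-k_0}\otimes\lambda^{-k'}$ with $0\leq k'<l$ by sums of negative powers of $A_0$. Since $\oX$ has rational singularities, Serre duality on $\tX$ gives
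\begin{equation}\label{van}
H^j(\tX,K\otimes\omega^{k_0}\otimes\lambda^k\otimes L^{-n})=0\qquad(j<r,\ n\geq C(k+1)).
\end{equation}

We claim that for every bounded family and every $j<r$ there is $e$ such that
\begin{equation}\label{pro}
H^j(\tX,E\otimes\lambda^k\otimes L^{-n-e})\to H^j(\tX,E\otimes\lambda^k\otimes L^{-n})
\end{equation}
is zero for $n\geq e(k+1)$. If $E=H\otimes A^b$ and $e$ is large and even, the inclusion of sheaves factors through $H\otimes K\otimes\omega^{a_0b-1}\otimes\lambda^k\otimes L^{-n-e/2}$. So the claim follows from \eqref{van}. In general use the sequence of Lemma \ref{bdd}(1). After one shift of $n$, a class for $E$ dies in $H\otimes A^b$, so it comes from $H^{j-1}$ of $E'$. By induction on $j$ it dies after a second shift.

The same argument applies to tame sequences modulo $\eps$, with $n=n_m\asymp m$. Here $k$ is fixed, and we absorb $\lambda^k$ into the bounded family. In place of \eqref{van} we use Theorem \ref{pos}(2) and \eqref{hodge}. Note that tensoring with $H$ does not change the spectrum.

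The divisors $B$ and $B_1$ are each bounded by a multiple of the other. So for some $C$, the inclusion $E(-CnB_1)\to E(-nB_1)$, twisted by $\lambda^k$, factors through \eqref{pro} when $n\geq C(k+1)$. By Lemma \ref{bdd}(2) we may compute its effect on cohomology on $X^*$. Finally, let $E$ be the extension of $\mV$. Comparing exponents on the rays of the fan gives
$$\mI_{Cn}(\mV)\subset\pi_*E(-nB_1)\subset\mI_{n/C}(\mV).$$
Both assertions follow.
\end{proof}

\section{A resolution by Jacobi forms}\label{s4}
From now on $r\geq1$, and we assume Theorem \ref{pos} in all smaller ranks.

\subsection{Theta decomposition}
Let $T\in\mC_F^\vee$ be integral on $\Gamma\cap U_F$. For $\Omega\subset F$ open, let $\mJ_T(\Omega)$ consist of the holomorphic functions $f$ on $p_F^{-1}(\Omega)$ which are invariant under $\Gamma\cap W_F$ and satisfy $f(uz)=e^{2\pi iT(u)}f(z)$ for $u\in U_{F,\CC}$. This defines a vector bundle $\mJ_T$ on $F$, which descends to $Y_F$. Put
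$$\|f\|_\Omega=\sup_{p_F^{-1}(\Omega)}|f|\,e^{2\pi T(\Phi_F)}.$$
The Fourier--Jacobi coefficients of a section of $\omega^k$ are sections of $\mJ_T\otimes\omega^k$.

We recall the classical theta decomposition (\cite{EZ}, \S5, \cite{Zi}, \S3). The form $T$ polarizes the family of abelian varieties over $F$ attached to $W_F/U_F$. So $\mJ_T$ is the pullback of a bundle of theta functions on a Siegel half space. The theta series $\vartheta_\nu$ with characteristics form an orthogonal basis for the $L^2$-metric along the fibres. Their norms are constant multiples of $\det(\mathrm{Im}\,Z)^{-1/4}$.

Let $-2\delta_F$ be the determinant of the Hodge bundle of this family, which extends to $Y_F^*$. It follows that $\mJ_T$ is $\delta_F$-flat, after multiplying its metric by a positive function independent of $T$.

At a component $F'\geq F$, use a symplectic basis adapted to $F'$. All exponents of the $\vartheta_\nu$ then have Schur complement zero. As the $\vartheta_\nu$ are linearly independent, the exponents of the coefficients $h_\nu$ of $f=\sum h_\nu\vartheta_\nu$ are the Schur complements of the exponents of $f$. Hence
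\begin{equation}\label{theta}
f\in\mI_n(\mJ_T)\iff\mu(T'/F)>n\text{ for all exponents $T'$ of $f$ at all }F'>F.
\end{equation}

There are finitely many $F$ modulo $\Gamma$. Let $C_0$ be a constant for which Proposition \ref{twist} holds on every $Y_F$ with $F\neq0$, with $\delta=\delta_F$ and $\lambda=\iota_F^*\omega$.

\subsection{Coefficient systems}
\begin{definition}
A \emph{system} $\mG$ consists of finite dimensional Hermitian spaces $\mG(F,T)$, for all $F$ and all real $T\in\mC_F^\vee$, together with transitive restriction maps $\mG(F',T')\to\mG(F,T'|F)$ of norm at most $1$. These data are required to be $\Gamma$-equivariant. The system is \emph{local with bounds $(a,b)$} if
\begin{itemize}
\item $\mG(F,T)=0$ unless $\mu(T)\geq a$, and
\item restriction from $(F',T')$ to $F$ is an isometric isomorphism whenever $\Lambda_F$ contains all $v\in\Lambda_{F'}$ with $T'(v)\leq b$.
\end{itemize}
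\end{definition}

For fixed $(F',T')$, a system gives a presheaf $F\mapsto\mG(F,T'|F)$ on the poset $[0,F']$. Let $\CC_{F'}$ be the presheaf with value $\CC$ at $F'$ and zero elsewhere. We say that $\mG$ has \emph{defect at most $i$} if, for all $(F',T')$,
$$\Ext^j(\CC_{F'},\mG)=0\qquad\text{for } j<\rk F'-i.$$
The following is a form of Folkman's crosscut argument \cite{Fo}.

\begin{lemma}\label{cross}
Let $F\leq F'$ have rank $i$, and let $Z$ be a finite set of elements of $[F,F']$ of rank $i+1$. Let $\mathcal{H}$ be the presheaf with value $\CC$ at those $F''\geq F$ that lie above no element of $Z$, and zero elsewhere. Then $\Ext^j(\CC_{F'},\mathcal{H})=0$ for $j<\rk F'-i$.
\end{lemma}

\begin{proof}
Let $I_{F''}$ be the presheaf with value $\CC$ on $[F'',F']$ and zero elsewhere. It is injective, since $\Hom(\mG,I_{F''})=\mG(F'')^\vee$. The presheaf $\mathcal{H}$ has a resolution whose $j$-th term is the sum of the $I_{F\vee F_1\vee\dots\vee F_j}$ over all $j$-element subsets of $Z$. Indeed, at $F''\geq F$ this is the augmented cochain complex of the simplex on the elements of $Z$ below $F''$. Each join has rank at most $i+j$, and $\Hom(\CC_{F'},I_{F''})=0$ unless $F''=F'$.
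\end{proof}

For $\theta\in[1,2]$, let $\mA_\theta(F,T)$ be $\CC$ if $\mu(T)>\theta$ and zero otherwise. Put $\mQ^1=\mA_1/\mA_\theta$. Given a system $\mQ^i$ and $\alpha>0$, define
$$\mP^i_\alpha(F',T')=\bigoplus_{\substack{F\leq F',\ \rk F=i\\ \mu(T'/F)>\alpha}}\mQ^i(F,T'|F).$$
Restriction to $F''$ keeps the summands with $F\leq F''$ and kills the others.

\begin{prop}\label{res}
There are $\alpha_1,\dots,\alpha_r>0$, independent of $\theta$, and exact sequences of systems
$$0\to\mQ^i\to\mP^i_{\alpha_i}\to\mQ^{i+1}\to0\qquad(1\leq i\leq r)$$
in which the first map factors through $\mP^i_{C_0\alpha_i}$. The system $\mQ^i$ vanishes in ranks less than $i$. All these systems are local, with bounds independent of $\theta$. The injections are bounded above and below in norm, uniformly in $F$, $T$ and $\theta$.
\end{prop}

\begin{proof}
We show by induction that in addition $\mQ^i$ has defect at most $i$. By Lemma \ref{cross} with $F=0$, the $\mA_\theta$ have defect at most $0$. So $\mQ^1$ has defect at most $1$. It is local with bounds $(1,2)$ and vanishes in rank $0$.

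Suppose $\mQ^i$ has been constructed, with bounds $(a,b)$. If $\rk F=i$ and $\mQ^i(F,T)\neq0$, then
\begin{equation}\label{supp}
\mu(T)\geq a,\qquad\Ht(T)\leq b.
\end{equation}
For if $\Ht(T)>b$, this space would be isomorphic to one of smaller rank. By Lemma \ref{red}(2) there is $\alpha_i>0$ with the following property: if $\mu(T')\geq a$ and $T'|F$ satisfies \eqref{supp}, then $\mu(T'/F)>C_0\alpha_i$. Hence the restriction maps define a morphism $\mQ^i\to\mP^i_{C_0\alpha_i}\subset\mP^i_{\alpha_i}$.

This morphism is an isomorphism in ranks at most $i$. For $\rk F'>i$ we have $\Hom(\CC_{F'},\mQ^i)=0$, so an element at $F'$ is determined by its proper restrictions. By induction on the rank, the morphism is injective. Let $\mQ^{i+1}$ be the cokernel in $\mP^i_{\alpha_i}$, with the quotient norms. By Lemma \ref{cross} the system $\mP^i_{\alpha_i}$ has defect at most $i$. So $\mQ^{i+1}$ has defect at most $i+1$.

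Next we check that $\mP^i_\alpha$ is local. The lower bound for $\mu$ follows from Lemma \ref{red}(2). Suppose that $T'|F$ satisfies \eqref{supp}, and that $F''>F$ has rank $i+1$ and $\mu((T'|F'')/F)\leq\alpha$. Enlarge the Schur complement until its minimum equals $\alpha$. This only increases $T'|F''$, so Lemma \ref{red}(2) gives $\Ht(T'|F'')\leq b'$ for some constant $b'\geq b$. Thus a face containing all $v$ with $T'(v)\leq b'$ contains every $F$ that can contribute a summand. It also contains every $F''$ that can exclude one. So $\mP^i_\alpha$ is local, and then so is $\mQ^{i+1}$.

By locality and Lemma \ref{red}(1), it is enough to bound the injections for finitely many $F'$ and for $T'$ in a compact set. Only finitely many $v$ then ever satisfy $T'(v)\leq b'$. The whole construction therefore depends on the truth values of finitely many inequalities, and only finitely many linear maps occur.
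\end{proof}

\subsection{The associated sheaves}
Fix $k\geq0$ and a sequence $\theta_m\in[1,2]$. Let $\mG$ be one of the systems above, and let $\mG_m$ be its value for $\theta=\theta_m$. We define a sheaf $\mS(\mG)$ on $X^*$. A section over an open set is a $\Gamma$-equivariant family
$$s_{m,F,T}\in\mG_m(F,T/m)\otimes\mJ_T\otimes\omega^k\qquad(T\text{ integral}),$$
defined on the preimage of that open set in each $F$. Near each point of each $F'$ we require, for some $\Omega$ and $C$,
\begin{align}
\|s_{m,F',T'}\|_\Omega&\leq e^{C(m+\Ht T')},\label{mod}\\
s_{m,F,T}&=\sum_{T'|F=T}\mathrm{res}\,(s_{m,F',T'})\qquad\text{for all }F\leq F'.\label{comp}
\end{align}
Keeping a single index $m$ defines a sheaf $\mS_m(\mG)$.

For $F$ of rank $i$ put
$$\mV_{F,m}=\bigoplus_{T\bmod\Gamma_F}\mQ^i_m(F,T/m)\otimes\mJ_T.$$
By \eqref{supp} we may choose the representatives with $T/m$ in a fixed compact set. In particular the sum is finite, and $\mV_{F,m}$ is a $\delta_F$-flat bundle on $Y_F$.

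\begin{lemma}\label{real}
The functor $\mS$ is exact on the sequence defining $\mQ^1$ and on the sequences of Proposition \ref{res}. Moreover
$$\mS(\mA_\theta)=(\mI_{\theta_mm}\otimes\omega^k)^\flat,\qquad
\mS(\mP^i_\alpha)=\bigoplus_{\substack{F\bmod\Gamma\\ \rk F=i}}\iota_{F*}(\mI_{\alpha m}(\mV_{F,m})\otimes\omega^k)^\flat.$$
The corresponding statements hold for $\mS_m$.
\end{lemma}

\begin{proof}
We first show that the stalk at $x\in F'$ consists of all germs of $\Gamma_x$-equivariant families $(s_{m,F',T'})$ satisfying \eqref{mod}. By Lemma \ref{red}(1), on the set \eqref{nbd} with $t$ large such a family satisfies
$$\sum_{T'}|s_{m,F',T'}|\leq e^{Cm}\sum_{T'}e^{-\pi T'(\Phi_{F'})}.$$
The last series converges locally uniformly. So we can define the $s_{m,F,T}$ near $x$ by \eqref{comp}. At a nearby point $x'\in F$, evaluate them on a set $\{p_F\in\overline{\Omega}',\ \Phi_F=y\}$, which is compact modulo $\Gamma\cap W_F$. This gives $\|s_{m,F,T}\|_{\Omega'}\leq e^{Cm+2\pi T(y)}$. The left side is invariant under $\Gamma_{x'}$, so we may move $T$ into a Siegel set. Lemma \ref{red}(1) then gives \eqref{mod} at $x'$. This proves the description of the stalk.

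Exactness follows, because our sequences have equivariant orthogonal splittings and all the maps are uniformly bounded. The two estimates just made also identify $\mS(\mA_\theta)$.

A section of $\mS(\mP^i_\alpha)$ is determined by its components of rank $i$. These lie in $\mI_{\alpha m}(\mV_{F,m})\otimes\omega^k$ by \eqref{theta}, and they are tame by \eqref{mod} and \eqref{supp}. Conversely, let tame sections $f_{m,F,T}$ of these sheaves be given, and extend them to all $(F,T)$ of rank $i$ by equivariance. Define the $F$-component of $s_{m,F',T'}$ to be the $T'$-th Fourier coefficient of $f_{m,F,T'|F}$. Then \eqref{comp} holds.

It remains to check \eqref{mod} at $x\in F'$. Apply Lemma \ref{red}(2) to $T'/m$. We may then assume that $F$ is in a finite set, $T/m=(T'|F)/m$ in a compact set, and $T'$ in a fixed Siegel set. For $y$ sufficiently deep in $\mC_{F'}$, the function $f_{m,F,T}$ is defined on $\{p_{F'}\in\overline\Omega,\ \Phi_{F'}=y\}$. This set is compact modulo $\Gamma\cap W_{F'}$. By tameness and the mean value inequality, $|f_{m,F,T}|\leq e^{Cm}$ there. So the $T'$-th coefficient has norm at most $e^{Cm+2\pi T'(y)}$, and $T'(y)\ll\Ht T'$. The number of components $F$ is bounded by locality, and \eqref{mod} follows.
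\end{proof}

\begin{prop}\label{inj}
Let $j<r$ and $k\geq0$.
\begin{enumerate}
\item There is $C$, independent of $k$, such that $H^j(X^*,\mI_{m'}\otimes\omega^k)\to H^j(X^*,\mI_m\otimes\omega^k)$ is injective for $C(k+1)\leq m\leq m'\leq2m$.
\item For every $\eps$ and every sequence $m'=m'(m)\in[m,2m]$, the map
$$H^j(X^*,(\mI_{m'}\otimes\omega^k)^\flat/\eps)\to H^j(X^*,(\mI_m\otimes\omega^k)^\flat/\eps)$$
is injective.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\theta_m=m'/m$. Write $H^j(\mG)$ for the cohomology of $\mS_m(\mG)$ in case (1), and of $\mS(\mG)/\eps$ in case (2). In case (1) take $C=C_0/\min\alpha_i$.

If $\rk F=i$, then $Y_F$ has $\Q$-rank $r-i$. By Lemma \ref{real} and Proposition \ref{twist}, the map $H^j(\mP^i_{C_0\alpha_i})\to H^j(\mP^i_{\alpha_i})$ is zero for $j<r-i$. Hence so is $H^j(\mQ^i)\to H^j(\mP^i_{\alpha_i})$. Thus $H^j(\mQ^i)$ is a quotient of $H^{j-1}(\mQ^{i+1})$. By descending induction on $i$ we get $H^j(\mQ^i)=0$ for $j<r-i$. The kernel in question is a quotient of $H^{j-1}(\mQ^1)$.
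\end{proof}

\section{The Hecke correspondences}\label{s5}
In this section sheaves on $X$ and their cohomology are algebraic. We prove Theorem \ref{pos}(1).

For $k\geq0$, the group $H^i(X,\omega^{-k})$ is the direct limit of the $H^i(\tX,\omega^{-k}\otimes L^m)$. Let $i>N-r$. By Serre duality, Lemma \ref{push} and Proposition \ref{inj}(1), the transition maps are surjective for $m\geq C(k+1)$. The cohomology of the $k$-th power of a line bundle on $\tX$ has dimension $O(k^N)$. Hence
\begin{equation}\label{growth}
\dim H^i(X,\omega^{-k})=O((k+1)^N)\qquad(i>N-r).
\end{equation}

\begin{prop}\label{alg}
One has $H^i(X,\mF)=0$ for all quasi-coherent $\mF$ and all $i>N-r$.
\end{prop}

\begin{proof}
Let $c$ be the largest degree in which some quasi-coherent sheaf has cohomology, and suppose that $c>N-r$. The functor $H^c$ is right exact. Every coherent sheaf is a quotient of a finite sum of bundles $\omega^{-k}$. So $H^c$ is finite dimensional on coherent sheaves.

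On quasi-coherent left $D_X$-modules, the functor $M\mapsto\mathbf{H}^{N+c}(X,\Omega^\bullet\otimes M)$ is right exact and commutes with direct sums. Its dual is therefore represented by a $D_X$-module $\mE$. The de Rham complex of $D_X\otimes\mF$ is quasi-isomorphic to $(\omega\otimes\mF)[-N]$. Hence
\begin{equation}\label{rep}
\Hom_{\mO}(\mF,\mE)=H^c(X,\omega\otimes\mF)^\vee.
\end{equation}
In particular $\mE\neq0$, and every twist of $\mE$ by a line bundle has a finite dimensional space of sections.

For $f:X'\to X$ finite \'etale, $f^*$ is right adjoint to $f_*$. So $f^*\mE$ represents the same functor on $X'$. If $f_1,f_2:X'\to X$ is the Hecke correspondence of some $g\in G(\Q)^+$, it follows that $f_1^*\mE\cong f_2^*\mE$. Recall also that Hecke orbits are dense in $X$.

\emph{The module $\mE$ is torsion-free.} Otherwise some $\mE\otimes\omega^k$ has a non-zero torsion section $s$. The section $f_1^*s$ defines a map $(f_{2*}\mO)^\vee\to\mE\otimes\omega^k$, whose image has support $f_2f_1^{-1}(\mathrm{supp}\,s)$. The bundle $f_{2*}\mO$ is flat and unitary. By Lemma \ref{bdd}(1), $(f_{2*}\mO)^\vee\otimes A^b$ is globally generated, with $b$ independent of $g$. So the supports of the torsion sections of $\mE\otimes\omega^k\otimes A^b$ cover a dense set. This is impossible, since these sections form a finite dimensional space.

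\emph{The module $\mE$ contains a non-zero vector bundle with connection.} If $\mE$ has rank at least $\rho$, it contains $(\omega^{-k_0})^{\oplus\rho}$ for some $k_0$. Then $h^0(\mE\otimes\omega^k)\geq\rho\,h^0(X^*,\omega^{k-k_0})$. By \eqref{growth} and \eqref{rep}, the rank of $\mE$ is finite.

Thus on some non-empty open set, $\mE$ has an $\mO$-coherent $D$-submodule $V$ of full rank. Such a submodule is unique, because $\mO$-coherent $D$-modules are locally free. Let $X_0$ be the largest open set on which it exists. By uniqueness and Galois descent, the formation of $X_0$ commutes with finite \'etale pullback. So the proper closed set $X\setminus X_0$ is stable under all Hecke correspondences, and is empty. We also have $f_1^*V\cong f_2^*V$.

\emph{The connection $V$ has regular singularities.} Consider the boundary divisor of $\tX$ attached to a ray in $\mC_F$. Let $\kappa$ be the Katz rank, that is, the largest slope, of $V$ at its generic point. Choose $g$ in the split centre of a Levi subgroup for $F$, acting on $U_F$ by a scalar $n>1$. The divisor at infinity of $X'$ attached to the same ray lies over the given divisor under both $f_1$ and $f_2$. The ramification indices are $e$ and $ne$ for some $e$. Pullback multiplies the Katz rank by the ramification index. So $e\kappa=ne\kappa$, and $\kappa=0$.

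By Deligne's comparison theorem \cite{De}, the algebraic de Rham cohomology of $V$ is the cohomology of $\Gamma$ with coefficients in its monodromy representation. It vanishes above degree $2N-r$ by \cite{BS}. But the inclusion $V\subset\mE$ shows that it is non-zero in degree $N+c>2N-r$. This is a contradiction.
\end{proof}

The direct system at the beginning of this section consists of finite dimensional spaces. Its transition maps are eventually surjective, and its limit is zero. Hence
$$H^i(\oX,\omega^{-k}\otimes L^m)=H^i(\tX,\omega^{-k}\otimes L^m)=0$$
for $i>N-r$, $k\geq0$ and $m$ large. Every coherent sheaf on $\oX$ has a left resolution by sums of negative powers of an ample bundle $\omega^l\otimes L^{-1}$. This proves Theorem \ref{pos}(1).

\section{The spectral gap and Dolbeault cohomology}\label{s6}
We return to the analytic topology and finish the induction.

\begin{proof}[Proof of Theorem \ref{pos}(2)]
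Put $E_m=K\otimes\omega^k\otimes L^{-m}$. Let $\sigma(m)^2$ be the minimum of $1$ and the eigenvalues of the Laplacian of $E_m$ in degrees less than $r$. By part (1) and Serre duality, $\sigma(m)>0$ for $m\geq m_0$. Let $m'$ be either of the sequences $2m$ and $2m-1$. We claim that
\begin{equation}\label{double}
\sigma(m')\geq e^{-Cm}\sigma(m).
\end{equation}

This is clear when $\sigma(m')=1$, and for those $m$ we put $\beta_m=0$. Otherwise let $\beta_m$ be an eigenform for $E_{m'}$ of norm $1$ with eigenvalue $\sigma(m')^2$, of the smallest possible degree $j<r$. It is orthogonal to the exact forms, and $\|\db\beta_m\|=\sigma(m')$. We treat each value of $j$ separately.

Take $\eps_m=\sigma(m')$. The sequence $(\sigma(m)\beta_m)$ defines a class in $H^j((E_{m'})^\flat/\eps)$. The inclusion $E_{m'}\to E_m$ has norm at most $e^{Cm}$. Apply \eqref{hodge} in $E_m$ to the image of $\sigma(m)\beta_m$. It is the sum of $\db$ of a form of norm at most $e^{Cm}$ and of a form of norm at most $e^{Cm}\eps_m$. So the class maps to zero in $H^j((E_m)^\flat/\eps)$.

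By Lemma \ref{push} and Proposition \ref{inj}(2), the class itself is zero. That is,
$$\sigma(m)\beta_m=\db\gamma_m+\sigma(m')\eta_m$$
in $E_{m'}$, with $\|\eta_m\|\leq e^{Cm}$. Taking the inner product with $\beta_m$ gives \eqref{double}.

Now halve $m$ repeatedly, rounding up, until it lies in $[m_0,2m_0]$. The integers that occur have sum $O(m)$. Hence $\sigma(m)\geq e^{-Cm}$.
\end{proof}

\begin{thm}\label{main}
Let $X=\Gamma\backslash\mD$ have dimension $N$ and $\Q$-rank $r$.
\begin{enumerate}
\item If $\mF$ is the analytification of an algebraic coherent sheaf on $X$, then $H^i(X,\mF)=0$ for $i>N-r$.
\item If $G$ is $\Q$-simple, the same holds for every holomorphic vector bundle on $X$.
\item There is an algebraic vector bundle whose analytification $E$ has $H^{N-r}(X,E)\neq0$.
\end{enumerate}
In particular, for $\Q$-simple $G$ the Dolbeault cohomological dimension of $X$ is $N-r$.
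\end{thm}

\begin{proof}
For $r=0$ the variety $X$ is compact and everything is clear. Let $r\geq1$.

(1) Fix $k\geq0$. By Theorem \ref{pos}(2) and the Hodge star, the Laplacian of $\omega^{-k}\otimes L^m$ is at least $e^{-Cm}$ in degrees $i>N-r$, for $m\geq m_0$. Let $p:Z\to\tX$ be the total space of $L^{-1}$, and put $M=p^*(\omega^{-k}\otimes L^{m_0})$. The map $p$ is Stein, so $H^i(Z,M)=H^i(\tX,p_*M)$.

By Taylor expansion along the fibres, $p_*M$ is the sheaf of sequences of sections $s_m$ of $\omega^{-k}\otimes L^m$, for $m\geq m_0$, with $|s_m|^{1/m}\to0$ locally uniformly. It has a fine resolution by sequences of forms with $(\|\beta_m\|+\|\db\beta_m\|)^{1/m}\to0$. This condition is not affected by factors $e^{Cm}$. So \eqref{hodge} gives $H^i(Z,M)=0$ for $i>N-r$.

The canonical section $s$ of $L$ is a function on $Z$, and $p$ maps the hypersurface $s=1$ isomorphically onto $X$. The exact sequence
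$$0\to M\xrightarrow{\ s-1\ }M\to\omega^{-k}|_X\to0$$
gives $H^i(X,\omega^{-k})=0$ for $i>N-r$. Every algebraic coherent sheaf on $X$ is a quotient of a finite sum of such bundles. Descending induction on $i$ proves (1).

(2) Suppose that $X^*\setminus X$ has codimension at least $3$. By Siu's theorem \cite{Siu}, a locally free sheaf on a manifold extends coherently across an analytic set of codimension at least $3$ in an ambient normal space. By GAGA on $X^*$, every holomorphic bundle on $X$ is then algebraic, and (1) applies.

If $r=1$, we use Malgrange's theorem \cite{Ma} that $H^N$ of a vector bundle vanishes on a connected non-compact manifold of dimension $N$. The only $\Q$-simple group with $r\geq2$ and boundary of codimension at most $2$ is $\mathrm{PGSp}_4$ over $\Q$. In that case Igusa's cusp forms $\chi_{10}$ and $\chi_{12}$ have no common zero \cite{Ig}. So a finite cover of $X$ is a union of two Stein open sets, and cohomology vanishes above degree $1=N-r$.

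(3) By \cite{BS}, for $\Gamma'\subset\Gamma$ of finite index, $H^{2N-r}(\Gamma',\CC)$ is the space of $\Gamma'$-coinvariants of the Steinberg module. The chambers of an apartment in the Tits building are finitely many rational points of a flag variety. They remain distinct modulo a large prime. If $\Gamma'$ is the corresponding principal congruence subgroup of $\Gamma$, the class of the apartment is therefore non-zero in the coinvariants.

Let $f:X'\to X$ be this cover. The Fr\"olicher spectral sequence gives $H^b(X,f_*\Omega^a_{X'})\neq0$ for some $a+b=2N-r$. Since $a\leq N$ we have $b\geq N-r$, and (1) forces equality.
\end{proof}

\begin{cor}
Let $G$ be $\Q$-simple and let $E$ be a holomorphic vector bundle on $X$. Then $H^j_c(X,E)=0$ for $j<r$. In particular, if $r\geq2$, every holomorphic section of $E$ defined outside a compact set agrees near infinity with a global section.
\end{cor}

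\begin{proof}
The Dolbeault complex of $\omega\otimes E^\vee$ is exact above degree $N-r$, so its differentials into those degrees have closed range. Serre duality gives the first assertion. The second follows from the case $j=1$.
\end{proof}

\begin{rem}
If $\Gamma$ is not neat, the vanishing statements hold for orbifold vector bundles on $\Gamma\backslash\mD$. One passes to a neat normal subgroup of finite index and takes invariants.
\end{rem}

\begin{thebibliography}{AMRT}
\bibitem[AG61]{AG61} A. Andreotti and H. Grauert, \emph{Algebraische K\"orper von automorphen Funktionen}, Nachr. Akad. Wiss. G\"ottingen (1961), 39--48.
\bibitem[AG62]{AG62} A. Andreotti and H. Grauert, \emph{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France \textbf{90} (1962), 193--259.
\bibitem[Ao]{Ao} H. Aoki, \emph{Estimating Siegel modular forms of genus 2 using Jacobi forms}, J. Math. Kyoto Univ. \textbf{40} (2000), 581--588.
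\bibitem[AMRT]{AMRT} A. Ash, D. Mumford, M. Rapoport and Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge University Press, 2010.
\bibitem[Bo]{Bo} A. Borel, \emph{Pseudo-concavit\'e et groupes arithm\'etiques}, Essays on Topology and Related Topics, Springer, 1970, 70--84.
\bibitem[BS]{BS} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. \textbf{48} (1973), 436--491.
\bibitem[BR15]{BR15} J. H. Bruinier and M. Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi \textbf{3} (2015), e7.
\bibitem[BR24]{BR24} J. H. Bruinier and M. Raum, \emph{Formal Siegel modular forms for arithmetic subgroups}, Trans. Amer. Math. Soc. Ser. B \textbf{11} (2024).
\bibitem[De]{De} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
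\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.
\bibitem[EZ]{EZ} M. Eichler and D. Zagier, \emph{The theory of Jacobi forms}, Birkh\"auser, 1985.
\bibitem[Fo]{Fo} J. Folkman, \emph{The homology groups of a lattice}, J. Math. Mech. \textbf{15} (1966), 631--636.
\bibitem[GR]{GR} H. Grauert and O. Riemenschneider, \emph{Verschwindungss\"atze f\"ur analytische Kohomologiegruppen auf komplexen R\"aumen}, Invent. Math. \textbf{11} (1970), 263--292.
\bibitem[Gr]{Gr} S. Grushevsky, \emph{Geometry of $\mathcal{A}_g$ and its compactifications}, Algebraic Geometry, Seattle 2005, Proc. Sympos. Pure Math. 80, Part 1, 2009, 193--234.
\bibitem[Ha]{Ha} R. Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.
\bibitem[HS]{HS} R. Hartshorne and R. Speiser, \emph{Local cohomological dimension in characteristic $p$}, Ann. of Math. \textbf{105} (1977), 45--79.
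\bibitem[Ig]{Ig} J. Igusa, \emph{On Siegel modular forms of genus two}, Amer. J. Math. \textbf{84} (1962), 175--200.
\bibitem[Ma]{Ma} B. Malgrange, \emph{Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution}, Ann. Inst. Fourier \textbf{6} (1956), 271--355.
\bibitem[Mo]{Mo} G. Mondello, \emph{On the cohomological dimension of the moduli space of Riemann surfaces}, Duke Math. J. \textbf{166} (2017), 1463--1515.
\bibitem[Mu]{Mu} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. \textbf{42} (1977), 239--272.
\bibitem[Og]{Og} A. Ogus, \emph{Local cohomological dimension of algebraic varieties}, Ann. of Math. \textbf{98} (1973), 327--365.
\bibitem[Siu]{Siu} Y.-T. Siu, \emph{Extending coherent analytic sheaves}, Ann. of Math. \textbf{90} (1969), 108--143.
\bibitem[To]{To} B. Totaro, \emph{Line bundles with partially vanishing cohomology}, J. Eur. Math. Soc. \textbf{15} (2013), 731--754.
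\bibitem[Zi]{Zi} C. Ziegler, \emph{Jacobi forms of higher degree}, Abh. Math. Sem. Univ. Hamburg \textbf{59} (1989), 191--224.
\end{thebibliography}

\end{document}
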